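# The Dot-Depth Problem Is Not Elementary

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quantifier alternation hierarchy of first-order logic on words, and the closely related dot-depth hierarchy, are studied through three decision problems: membership, separation and covering. Algorithms have been published for the first few levels, but little is known about the inherent cost of these problems: the published lower bounds stop at PSPACE-hardness.

We prove lower bounds that grow by one exponential with each level. Separation and covering for $\Sigma_n$ are $(n-3)$-EXPSPACE-hard. Membership for $\Sigma_n$, for $\mathcal B\Sigma_n$ and for dot-depth $n$ is $(n-4)$-EXPSPACE-hard, even when the input is the multiplication table of an aperiodic monoid. Consequently, no algorithm of elementary complexity computes the dot-depth of a star-free language, already over two letters.

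The proof combines three reductions. Two of them show that $\Sigma_n$-covering, $\Sigma_n$-separation and $\Sigma_{n+1}$-membership are equivalent for $n\ge3$. The third simulates exponentially large instances at one level by small instances at the next.

## 1. Introduction

By the theorems of Schützenberger [Sch65] and of McNaughton and Papert [MP71], one can decide whether a regular language is star-free, or equivalently, definable in first-order logic. The next question is how many quantifier alternations a definition requires. This is the *dot-depth problem* of Cohen and Brzozowski [CB71], in the logical form given by Thomas [Tho82]. It asks for a *membership* algorithm for each level of the hierarchy.

Level one was settled by Simon [Sim75] and Knast [Kna83]. Further progress came from two more general problems: *separation*, and the *covering problem* of Place and Zeitoun [PZ18a]. Covering algorithms have been published up to $\mathcal B\Sigma_2$ [PZ21] and $\Sigma_3$ [Pla18]. They yield membership algorithms up to dot-depth three [PZ26] and $\Sigma_4$ [Pla18].

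These algorithms manipulate increasingly large objects, and the conclusion of [PZ18a] asks for complexity bounds. The available results do not suggest a high cost.

- Membership for level one is NL-complete for deterministic automata [CH91].
- Separation is P-complete for $\mathcal B\Sigma_1$ [Mas18] and PSPACE-complete for $\Sigma_2$. For $\mathcal B\Sigma_2$, it is PSPACE-hard and in EXPTIME [PZ18b].
- For full first-order logic, membership is PSPACE-complete [CH91] and separation is in EXPTIME [PZ16].

One might therefore hope that all levels fit in a single class such as EXPTIME.

**Contributions.** We show that they do not fit in any elementary class. We write $\Sigma_n^+$, $\Pi_n^+$ and $\mathcal B\Sigma_n^+$ for the levels with the successor relation, so that $\mathcal B\Sigma_n^+$ is dot-depth $n$. By convention, $0$-EXPSPACE is PSPACE.

**Theorem 1.1.** *The following lower bounds hold under polynomial-time reductions, over an alphabet that depends only on $n$.*

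1. *For $n\ge3$, separation and covering for $\Sigma_n$ are $(n-3)$-EXPSPACE-hard.*
2. *For $n\ge4$, membership for each of $\Sigma_n,\Pi_n,\mathcal B\Sigma_n,\Sigma_n^+,\Pi_n^+,\mathcal B\Sigma_n^+$ is $(n-4)$-EXPSPACE-hard. This holds for star-free inputs, given either by deterministic automata or by their syntactic morphisms.*

*For $\mathcal B\Sigma_n^+$ and deterministic automata, two letters suffice.*

**Corollary 1.2.** *No algorithm running in elementary time computes the dot-depth of a star-free language over two letters from a deterministic automaton.*

Let us describe the three reductions behind the theorem.

***First step: from covering to separation.*** Covering takes an arbitrary number of languages as input, while separation takes two. We show that for $n\ge3$, $\Sigma_n$-covering reduces in logarithmic space to $\Sigma_n$-separation (Theorem 4.1).

***Second step: from separation to membership.*** Place and Zeitoun reduced $\Sigma_{n+1}$-membership to $\Sigma_n$-separation [PZ19]. We prove the converse (Theorem 5.1). The same reduction applies to $\mathcal B\Sigma_{n+1}$-membership. Covering was proposed in [PZ18a] as a tool for attacking membership, and the first two steps show that it is unavoidable: a membership algorithm for level $n+1$ yields a covering algorithm for $\Sigma_n$.

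***Third step: one exponential per level.*** We show that $\Sigma_{n+1}$-separation for ordinary automata simulates $\Sigma_n$-separation of a fixed language from an automaton with exponentially many states (Theorem 6.2). This step can be iterated.

All three reductions use *hidden bits*: words that carry a Boolean value which level $n+1$ can read and level $n$ cannot.

**Related work.** Stockmeyer's non-elementary lower bound for first-order satisfiability [Sto74] comes from the succinctness of formulas. Our inputs are explicit automata or monoids, so that argument does not apply.

We borrow several ideas. The existence of hidden bits is a form of the strictness of the hierarchy [BK78, Tho84]. Annotating the runs of an automaton with tags that a logic cannot distinguish appears in [PZ18b], where it serves to replace automata by monoids. Checking a computation with many small automata is due to Kozen [Koz77]. Raising complexity through succinct inputs is due to Galperin and Wigderson [GW83] and to Papadimitriou and Yannakakis [PY86].

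**Organization.** Section 2 fixes the terminology and Section 3 introduces hidden bits. The three reductions occupy Sections 4, 5 and 6. We prove Theorem 1.1 in Section 7.

## 2. Preliminary definitions

In this section, we recall the two hierarchies, the three problems, and the preorders that we use to reason about them.

### 2.1. Quantifier alternation and dot-depth

A word is a structure whose elements are its positions, with the order $<$ and one unary predicate per letter. Consider a first-order formula in which only atoms are negated. It is $\Sigma_n$ if, along each branch of its parse tree, the quantifiers form at most $n$ alternating blocks, the first being existential when there are exactly $n$. Its *rank* is its quantifier nesting depth.

We also write $\Sigma_n$ for the class of languages defined by such sentences, $\Pi_n$ for their complements, and $\mathcal B\Sigma_n$ for their Boolean combinations. We have $\mathcal B\Sigma_n\subseteq\Sigma_{n+1}\cap\Pi_{n+1}$. The classes $\mathcal B\Sigma_n$ form the Straubing–Thérien hierarchy [PP86].

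Adding predicates for the successor relation and for the first and last positions gives $\Sigma_n^+$, $\Pi_n^+$ and $\mathcal B\Sigma_n^+$. The class $\mathcal B\Sigma_n^+$ consists of the languages of dot-depth at most $n$ [Tho82].

We use the following standard properties without mention. The class $\Sigma_n$ is closed under union, intersection, concatenation and inverse morphisms. The class $\Sigma_2$ contains the finite languages and the languages $B^*$, where $B$ is a set of letters. Hence, having a given prefix, suffix or factor is a $\Sigma_2$ property. For $n\ge2$, belonging to $\Sigma_n$ or $\Pi_n$ does not depend on the ambient alphabet.

**Fact 2.1.** *Let $n\ge2$, let $D,E$ be disjoint alphabets, and let $P\subseteq D^*$ be in $\Pi_n$. Then $(D^*E)^*\in\Sigma_2$ and $(PE)^*\in\Pi_n$.*

*Proof.* We have $(D^*E)^*=\{\varepsilon\}\cup(D\cup E)^*E$. The complement of $(PE)^*$ is
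$$(D\cup E)^*D\ \cup\ (D^*E)^*\,(D^*\setminus P)\,E\,(D\cup E)^*,$$
which is in $\Sigma_n$. ∎

### 2.2. Membership, separation and covering

Let $\mathcal C$ be a class of languages.

- *Membership* asks whether a regular language belongs to $\mathcal C$.
- *Separation* asks whether $L$ is $\mathcal C$-separable from $L'$, that is, whether some $S\in\mathcal C$ contains $L$ and is disjoint from $L'$.
- *Covering* [PZ18a] asks whether $(L,\{L_1,\dots,L_m\})$ is $\mathcal C$-coverable. This means that $L$ is contained in a finite union of languages of $\mathcal C$, each disjoint from at least one $L_i$.

Separation is the case $m=1$ of covering. For these two problems, inputs are nondeterministic automata (NFAs), possibly with $\varepsilon$-transitions. For membership, inputs are deterministic automata (DFAs) or morphisms into monoids given by their multiplication tables.

Let $\exp_0(s)=s$ and $\exp_{h+1}(s)=2^{\exp_h(s)}$. The class $h$-EXPSPACE contains the problems decidable in space $\exp_h(p(s))$ for some polynomial $p$, where $s$ is the input length.

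### 2.3. Canonical preorders

We write $u\preceq_{n,k}v$ when every $\Sigma_n$ sentence of rank at most $k$ that holds in $u$ also holds in $v$. The associated equivalence is $\equiv_{n,k}$. The following properties are classical; see [PZ19], in particular for the fourth.

**Lemma 2.2.** *Let $n\ge1$ and $k\ge0$.*

1. *The equivalence $\equiv_{n,k}$ has finite index, and every set that is upward closed for $\preceq_{n,k}$ is in $\Sigma_n$.*
2. *The preorder $\preceq_{n,k}$ is compatible with concatenation and preserved by morphisms.*
3. *If $u\preceq_{n+1,k}v$, then $v\preceq_{n,k}u$.*
4. *There is $N$ such that $x\preceq_{n,k}y$ implies $y^{p}\preceq_{n+1,k}y^{q}\,x\,y^{r}$ for all $p,q,r\ge N$.*

For $k$ large enough, a given $\Sigma_n$ language is upward closed, a given $\Pi_n$ language is downward closed, and a given $\mathcal B\Sigma_n$ language is a union of $\equiv_{n,k}$-classes. We shall often enlarge a rank so that this holds for finitely many specified languages.

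**Lemma 2.3 (Splitting).** *For all $n,k,r$, there is $k'$ with the following property. If $t\le r$ and $u_1\cdots u_t\preceq_{n,k'}v$, then $v=v_1\cdots v_t$ with $u_i\preceq_{n,k}v_i$ for all $i$.*

*Proof.* The product of the $\preceq_{n,k}$-upward closures of $u_1,\dots,u_t$ is in $\Sigma_n$. There are finitely many such products. Choose $k'$ so that they are all upward closed for $\preceq_{n,k'}$. ∎

**Lemma 2.4.** *The pair $(L,\{L_1,\dots,L_m\})$ is not $\Sigma_n$-coverable if and only if, for every $k$, there are $x\in L$ and $y_i\in L_i$ with $x\preceq_{n,k}y_i$ for all $i\le m$.*

*Proof.* Assume that such words exist, and consider a finite cover of $L$ by $\Sigma_n$ languages. For $k$ large, the member that contains $x$ contains every $y_i$, so it meets every $L_i$.

Conversely, assume that there are no such words for some $k$. The upward closures of the words of $L$ form a finite cover by $\Sigma_n$ languages, each disjoint from some $L_i$. ∎

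We use this criterion throughout, including for separation.

## 3. Hidden bits

We now introduce the device shared by the three reductions, and use it to annotate words.

### 3.1. Definition and existence

**Definition 3.1.** A *hidden bit of level $n$* is a partition of some free monoid $C^*$ into two $\Sigma_{n+1}$ languages $H_0,H_1$ such that, for every $k$, there are $h_0\in H_0$ and $h_1\in H_1$ with $h_0\equiv_{n,k}h_1$.

We obtain hidden bits from a construction that will serve again in Section 5. Let $X,Y\subseteq D^*$ be disjoint and let $E=\{\#_0,\#_1\}$ consist of two new letters. A word of $(D^*E)^*$ is a sequence of *blocks* from $D^*$, each followed by a letter of $E$. We define $F(X,Y)$ as the set of words of $((X\cup Y)E)^*$ in which the first block belonging to $X$, if there is one, is followed by $\#_0$.

**Lemma 3.2.**

1. *Let $n\ge1$. If $X$ is not $\Sigma_n$-separable from $Y$, then for every $k$ there are $w\in F(X,Y)$ and $w'\notin F(X,Y)$ with $w\equiv_{n+1,k}w'$.*
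2. *Let $n\ge2$. If $X$ is $\Sigma_n$-separable from $Y$ and $X\cup Y\in\Pi_{n+1}$, then $F(X,Y)\in\Pi_{n+1}$.*

*Proof.* For the first item, take $x\in X$ and $y\in Y$ with $x\preceq_{n,k}y$. Let
$$z=y\#_0\,y\#_1,\qquad z_0=x\#_0\,y\#_1,\qquad z_1=y\#_0\,x\#_1.$$
Then $z_0,z_1\preceq_{n,k}z$. With $N$ as in Lemma 2.2(4), define $w_0=z^N$ and $w_t=z^N\,z_{t\bmod2}\,w_{t-1}$ for $t\ge1$.

Each of these words begins with $z^N$, and $z^N\preceq_{n+1,k}z^Nz_bz^N$ for $b=0,1$. Hence
$$w_0\preceq_{n+1,k}w_1\preceq_{n+1,k}w_2\preceq_{n+1,k}\cdots.$$
Since the index is finite, two consecutive words of this chain are equivalent. Finally, $w_t\in F(X,Y)$ exactly when $t$ is even.

For the second item, let $S\subseteq D^*$ be a $\Sigma_n$ separator. Then
$$F(X,Y)=((X\cup Y)E)^*\ \setminus\ \big(((D^*\setminus S)E)^*\,S\,\#_1\,(D\cup E)^*\big).$$
By Fact 2.1, the first language is in $\Pi_{n+1}$ and the subtracted one is in $\Sigma_{n+1}$. ∎

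**Corollary 3.3.** *Hidden bits of level $n$ exist for every $n\ge1$.*

*Proof.* For $n=1$, take $H_1=a\{a,b\}^*$ and $H_0=\{\varepsilon\}\cup b\{a,b\}^*$. For $N$ large, $(ab)^N\equiv_{1,k}(ba)^N$, since both words contain every word of length $N$ as a scattered subword.

Given a hidden bit of level $n$, let $F=F(H_1,H_0)$. Lemma 3.2(2), applied at level $n+1$, gives $F\in\Pi_{n+2}$. Moreover,
$$F=(H_0E)^*\ \cup\ (H_0E)^*H_1\#_0(C^*E)^*$$
is in $\Sigma_{n+2}$. By Lemma 3.2(1), $F$ and its complement form a hidden bit of level $n+1$. ∎

### 3.2. Tables

Fix an alphabet $A$ and a hidden bit of level $n$ over a disjoint alphabet $C$. Take two new letters $e$ and $\diamond$. Let $A_e=A\cup\{e\}$ and $D=A_e\cup C\cup\{\diamond\}$. The morphism $\pi:D^*\to A^*$ erases the letters outside $A$.

A *row of width $m$* is a word
$$a\ c_1\diamond c_2\diamond\cdots c_m\diamond\qquad(a\in A_e,\ c_j\in C^*).$$
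Its *letter* is $a$, and its $j$-th *bit* is the value $b$ such that $c_j\in H_b$. A *table* is a nonempty concatenation of rows of the same width. Its *label* is the sequence of the letters of its rows.

The next two lemmas express that the bits of a table are invisible at level $n$ and can be checked at level $n+1$.

**Lemma 3.4.** *Let $h_0\in H_0$ and $h_1\in H_1$ satisfy $h_0\equiv_{n,k}h_1$. Let $u,v$ be tables of width $m$ in which every $c_j$ is $h_0$ or $h_1$. If their labels $x,y$ satisfy $x\preceq_{n,k}y$, then $u\preceq_{n,k}v$.*

*Proof.* Let $\varphi$ be the morphism $a\mapsto a(h_0\diamond)^m$. By Lemma 2.2(2), we have $u\equiv_{n,k}\varphi(x)\preceq_{n,k}\varphi(y)\equiv_{n,k}v$. ∎

A *pattern* prescribes the letter of a row and some of its bits. A *constraint* forbids one of the following: that the first row match a given pattern, that the last row do so, that some row do so, or that two consecutive rows match two given patterns.

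**Lemma 3.5.** *The tables of width $m$ satisfying a given constraint form a $\Pi_{n+1}$ language. A DFA for it with $O(m)$ states can be computed in logarithmic space.*

*Proof.* A word fails to be a table of width $m$ exactly when it is empty, begins outside $A_e$, or belongs to one of
$$D^*C\,Z,\qquad D^*A_e(C^*\diamond)^jZ\ \ (j<m),\qquad D^*A_e(C^*\diamond)^{m+1}D^*,$$
where $Z=\{\varepsilon\}\cup A_eD^*$. This is a $\Sigma_2$ condition.

The rows matching a pattern form a language $aX_1\diamond\cdots X_m\diamond$ with $X_j\in\{H_0,H_1,C^*\}$, which is in $\Sigma_{n+1}$. Thus, on tables, violating the constraint is a $\Sigma_{n+1}$ condition.

The DFA stores the current column and runs a fixed DFA for $H_1$ on each $c_j$. It also stores a bounded number of flags, recording whether the previous row and the current partial row match the patterns. ∎

## 4. From covering to separation

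In this section, we replace an arbitrary number of languages by a single one, without changing the level.

**Theorem 4.1.** *Let $n\ge3$. From NFAs for $L,L_1,\dots,L_m\subseteq A^*$, one can compute in logarithmic space NFAs for two languages $K,T$ such that $(L,\{L_1,\dots,L_m\})$ is $\Sigma_n$-coverable if and only if $K$ is $\Sigma_n$-separable from $T$. Moreover, $K$ and the new alphabet depend only on $n$, $A$ and $L$.*

The last sentence will allow us to iterate the reduction.

### 4.1. The construction

Fix a hidden bit of level $n-1$ over a new alphabet $C$, so that $H_0,H_1\in\Sigma_n$. We add the five letters $\langle$, $\rangle$, $[$, $]$ and $\dagger$. There are two kinds of *tokens*:

- an *item* is a word $\langle x\rangle$ with $x\in A^*$;
- a *marker of level $i\ge1$* is a word $[\dagger^i c]$ with $c\in C^*$.

Let $M_i^b=[\dagger^iH_b]$ and $M_i=M_i^0\cup M_i^1$. Let $W_i$ be the set of token sequences whose markers all have level less than $i$. Let $U_i\subseteq W_i$ consist of those sequences whose items all belong to $\langle L_i\rangle$. We define
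$$K=\big(\langle L\rangle\cup[\dagger^+H_0]\big)^*$$
and $T=T_m$, where
$$T_0=\langle A^*\rangle,\qquad T_i=(T_{i-1}M_i^0)^*\ \,W_iM_i^1\ \,(U_iM_i^0)^*.$$
Note that $T_i\subseteq W_{i+1}$. Since $T_{i-1}$ occurs only once in the expression for $T_i$, the language $T$ has an NFA of polynomial size, which can be written in logarithmic space.

The intuition is as follows. Words of $K$ have no marker in $M_i^1$. If such a word is below a word of $T_i$, the marker must have been inserted inside a repetition. The repeated part then has to match both what precedes the marker, namely $T_{i-1}$, and what follows it, namely $U_i$.

### 4.2. Completeness

Assume that the pair is not coverable, and fix $k$. Take $x\in L$ and $y_i\in L_i$ with $x\preceq_{n,k}y_i$. Take $h_0\in H_0$ and $h_1\in H_1$ with $h_0\equiv_{n-1,k}h_1$, and let $\mu_i^b=[\dagger^ih_b]$. Let $N$ be given by Lemma 2.2(4) for level $n-1$.

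Starting from $u_0=v_0=\langle x\rangle$, define
$$u_i=(u_{i-1}\mu_i^0)^N,\qquad v_i=(v_{i-1}\mu_i^0)^N\ u_{i-1}\mu_i^1\ (u'_{i-1}\mu_i^0)^N,$$
where $u'_{i-1}$ is obtained from $u_{i-1}$ by replacing each item with $\langle y_i\rangle$. Then $u_i\in K$ and $v_i\in T_i$.

We check by induction that $u_i\preceq_{n,k}v_i$. Since $u_{i-1}\mu_i^1\preceq_{n-1,k}u_{i-1}\mu_i^0$, Lemma 2.2(4) gives
$$u_i\ \preceq_{n,k}\ (u_{i-1}\mu_i^0)^N\ u_{i-1}\mu_i^1\ (u_{i-1}\mu_i^0)^N.$$
The right-hand side is below $v_i$, because $u_{i-1}$ is below both $v_{i-1}$ and $u'_{i-1}$. Hence, $K$ is not $\Sigma_n$-separable from $T$.

### 4.3. Soundness

The converse follows from the case $i=m$ of the next lemma, since every item of a word of $K$ belongs to $\langle L\rangle$.

**Lemma 4.2.** *Let $0\le i\le m$. For every $k$, there is $k'$ with the following property. If $u\in K$, $v\in T_i$ and $u\preceq_{n,k'}v$, then there are an item $\langle x\rangle$ of $u$ and words $y_j\in L_j$ such that $x\preceq_{n,k}y_j$ for $1\le j\le i$.*

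*Proof.* We use induction on $i$. For $i=0$, the word $v$ contains the letter $\langle$. So does $u$ when $k'\ge1$, and therefore $u$ has an item.

Let $i\ge1$. Call *segment* a word of $W_iM_i$. A word has at most one factorization into segments. We first observe that the relevant formats are definable.

Being a token sequence depends only on the first letter, the last letter and the factors of length two. The language $W_i$ additionally forbids the factor $\dagger^i$. Hence $W_i\in\mathcal B\Sigma_2$. The language $(W_iM_i)^+$ consists of the words of $W_{i+1}$ having a suffix in $M_i$, so it is also in $\mathcal B\Sigma_2$. As $n\ge3$, all the languages
$$A^*,\quad\{\langle\},\quad\{\rangle\},\quad M_i,\quad W_iM_i^0,\quad(W_iM_i)^*,$$
as well as the complement of $(W_iM_i)^+$, belong to $\Sigma_n$. Enlarging $k$, we assume that they are upward closed for $\preceq_{n,k}$.

We now choose ranks $k\le k_1\le k_2\le k'$.

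- The rank $k_1$ satisfies the induction hypothesis for $k$. It also allows splitting into five factors at rank $k$, in the sense of Lemma 2.3.
- The rank $k_2$ allows splitting into two factors at rank $k_1$.
- The rank $k'$ allows splitting into $3t$ factors at rank $k_2$, where $t$ is the index of $\equiv_{n,k_2}$.

Let $u\in K$ and $v\in T_i$ with $u\preceq_{n,k'}v$. Since $v$ is a nonempty sequence of segments, so is $u$. Every segment of $u$ belongs to $W_iM_i^0$.

*Finding a repetition.* We group the segments of $u$ into parts. The first part runs from the first segment to the last segment that is $\equiv_{n,k_2}$-equivalent to it. We then repeat with the remaining suffix. Different parts begin with inequivalent segments, so there are at most $t$ parts. Each part is either a single segment, or a product $s\,w\,s'$ where $s\equiv_{n,k_2}s'$ are segments and $w$ is a sequence of segments.

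This writes $u$ as a product of at most $3t$ factors. We split $v$ accordingly. The image of a factor $w$ is a sequence of segments. The image of each other factor is a single segment in $W_iM_i^0$. Thus, the splitting respects the factorization of $v$ into segments.

The word $v$ has a segment in $W_iM_i^1$. It must lie in the image of the middle factor of some part $s\,w\,s'$. By the definition of $T_i$, the image of $s$ is then in $T_{i-1}M_i^0$, and the image of $s'$ is in $U_iM_i^0$. Since $s\equiv_{n,k_2}s'$, the segment $s$ is below both images at rank $k_2$.

*Applying induction.* Write $s=u'\mu$ with $\mu\in M_i$. Then $u'\in K$. We split both images along this factorization. The image of $\mu$ is a marker, so it is the final token. We obtain
$$u'\preceq_{n,k_1}v'\in T_{i-1}\qquad\text{and}\qquad u'\preceq_{n,k_1}v''\in U_i.$$
The induction hypothesis, applied to $u'$ and $v'$, gives an item $\langle x\rangle$ of $u'$ and the words $y_1,\dots,y_{i-1}$.

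Finally, write $u'=p\langle x\rangle q$ and split $v''$ into five factors. This yields $v''=p'\langle y_i\rangle q'$ with $y_i\in A^*$ and $x\preceq_{n,k}y_i$. Since $v''\in U_i$, we have $y_i\in L_i$. ∎

This completes the proof of Theorem 4.1.

## 5. From separation to membership

We now turn two languages into one. Lemma 3.2 does this when their union is in $\Pi_{n+1}$, whereas arbitrary inputs need not even be star-free. We solve this by recording accepting runs in hidden bits.

**Theorem 5.1.** *Let $n\ge2$. From NFAs for $L_1,L_2\subseteq A^*$, one can compute in polynomial time a DFA and the syntactic morphism of a language $F\in\Pi_{n+2}$ such that:*

1. *if $L_1$ is $\Sigma_n$-separable from $L_2$, then $F\in\Pi_{n+1}$;*
2. *otherwise, for every $k$ there are $w\in F$ and $w'\notin F$ with $w\equiv_{n+1,k}w'$. In particular, $F\notin\mathcal B\Sigma_{n+1}$.*

*The alphabet of $F$ depends only on $n$ and $A$.*

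*Proof.* Remove the $\varepsilon$-transitions, and assume that the state sets of the two automata $\mathcal A_1,\mathcal A_2$ partition $\{1,\dots,m\}$. We use tables of width $m$ with a hidden bit of level $n$. A row has *type* $(a,q)$ if its letter is $a$ and its only bit equal to $1$ is the $q$-th.

Let $R_i$ be the set of tables whose rows have types
$$(e,q_0)(a_1,q_1)\cdots(a_\ell,q_\ell),$$
where $q_0\xrightarrow{a_1}q_1\cdots\xrightarrow{a_\ell}q_\ell$ is an accepting run of $\mathcal A_i$. The languages $R_1,R_2$ are disjoint. Each is defined by finitely many constraints, so it is in $\Pi_{n+1}$ by Lemma 3.5. We let $F=F(R_1,R_2)$.

*Correctness.* We claim that $L_1$ is $\Sigma_n$-separable from $L_2$ if and only if $R_1$ is $\Sigma_n$-separable from $R_2$. If $S$ separates the first pair, then $\pi^{-1}(S)$ separates the second. Conversely, let $x\in L_1$ and $y\in L_2$ with $x\preceq_{n,k}y$. Writing accepting runs with $h_0$ and $h_1$ gives tables in $R_1$ and $R_2$ with labels $ex$ and $ey$. They are related by $\preceq_{n,k}$, by Lemma 3.4. This proves the claim.

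Both items now follow from Lemma 3.2. Moreover, the complement of $R_2$ is always a $\Sigma_{n+1}$ separator of $R_1$ from $R_2$. Hence $F\in\Pi_{n+2}$, by the same lemma.

*Complexity.* Call *unit* a row having a type, or a letter $\#_b$, which is its own type. The language $F$ consists of the sequences of units whose sequence of types lies in some language $F_0$. This language is the intersection of two conditions:

- a condition on the first type, the last type and the pairs of consecutive types;
- the condition that, after the first type with a state of $\mathcal A_1$, the next letter $\#_b$ is $\#_0$.

The first condition is recognized by a monoid of size quadratic in the number of types, and the second by a monoid of constant size. Thus, $F_0$ has a syntactic monoid of polynomial size. Decoding rows on the fly gives a DFA of polynomial size for $F$.

It remains to bound the syntactic monoid of $F$. The words that are not factors of words of $F$ form a single class. Any other word can be written $p\,t\,s$, where $t$ is a sequence of units, and $p$ and $s$ are factors of units. Its syntactic class is determined by the class for $F_0$ of the type sequence of $t$, together with the following data for each of $p$ and $s$:

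- its letter from $A_e\cup\{\#_0,\#_1\}$, if any;
- its number of letters $\diamond$;
- which of its inner cells $c_j$ belongs to $H_1$, if any;
- the syntactic classes for $H_1$ of its first and last cells, which may be incomplete.

There are polynomially many possibilities. We may therefore minimize the DFA and enumerate its transition monoid in polynomial time. ∎

**Corollary 5.2.** *For $n\ge3$, the following problems are equivalent under polynomial-time Turing reductions: $\Sigma_n$-covering, $\Sigma_n$-separation, and $\Sigma_{n+1}$-membership for languages given by morphisms.*

*Proof.* Separation is a special case of covering. Theorems 4.1 and 5.1 reduce covering to separation, and separation to membership.

The remaining reduction is from [PZ19]. Let $\alpha$ be the syntactic morphism of a regular language, with the syntactic order, and let $s^\omega$ denote the idempotent power of $s$. The language is in $\Sigma_{n+1}$ if and only if $s^\omega\le s^\omega ts^\omega$ whenever $\alpha^{-1}(t)$ is not $\Sigma_n$-separable from $\alpha^{-1}(s)$. This requires quadratically many separation tests. ∎

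## 6. One exponential per level

This section contains the source of the lower bound. We first show that covering at level $n+1$ can express an intersection of many languages at level $n$. We then use such intersections to describe exponentially large automata.

### 6.1. Intersections

**Lemma 6.1.** *Let $n\ge2$ and $L\subseteq D^*$. Let $P_1,\dots,P_r\subseteq D^*$ be in $\Pi_{n+1}$, and let $P$ be their intersection. Take a new letter $\#$ and let $G=(D^*\#)^*$. Then $L$ is $\Sigma_n$-separable from $P$ if and only if*
$$\big(G,\ \{\,GL\#G,\ (P_1\#)^*,\dots,(P_r\#)^*\,\}\big)$$
*is $\Sigma_{n+1}$-coverable.*

*Proof.* Assume that $L$ is not separable from $P$, and fix $k$. Take $x\in L$ and $y\in P$ with $x\preceq_{n,k}y$. The word $u=(y\#)^N$ belongs to $G$ and to every $(P_j\#)^*$. For $N$ large, Lemma 2.2(4) gives
$$u\preceq_{n+1,k}(y\#)^N\,x\#\,(y\#)^N\in GL\#G.$$
Hence, the pair is not coverable.

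Conversely, assume that the pair is not coverable. Fix $k$ so large that the $\Sigma_2$ languages $G$, $D^*$ and $\{\#\}$ are upward closed for $\preceq_{n,k}$. For every $k'$, some word $u$ is below a word of each of the $r+1$ listed languages for $\preceq_{n+1,k'}$. We take $k'$ sufficiently large.

By Fact 2.1, each $(P_j\#)^*$ is in $\Pi_{n+1}$, so it is downward closed and contains $u$. Thus $u\in(P\#)^*$. Moreover, $u\preceq_{n+1,k'}p\,x\,\#\,q$ for some $p,q\in G$ and $x\in L$. By Lemma 2.2(3), we have $p\,x\,\#\,q\preceq_{n,k'}u$.

Splitting gives $u=p'\,y\,\#\,q'$ with $p'\in G$, $y\in D^*$ and $x\preceq_{n,k}y$. The word $y$ is a block of $u$, so $y\in P$. Hence, $L$ is not separable from $P$. ∎

### 6.2. Succinct automata

A *succinct automaton* over $A$ has state set $\{0,1\}^m$. It is given by an initial state, a final state, and a Boolean circuit $\Gamma_a$ of fan-in at most two for each $a\in A_e$. There is a transition $q\xrightarrow{a}q'$ when $\Gamma_a(q,q')$ is true. Its language consists of the labels of the accepting runs, with the letter $e$ erased.

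**Theorem 6.2.** *Let $n\ge2$ and let $L\subseteq A^*$ be regular. There is a regular language $L'$ with the following property. From a succinct automaton $\mathcal B$ over $A$, one can compute in logarithmic space an NFA $\mathcal B'$, over the alphabet of $L'$, such that*
$$L\text{ is }\Sigma_n\text{-separable from }L(\mathcal B)\iff L'\text{ is }\Sigma_{n+1}\text{-separable from }L(\mathcal B').$$

*Proof.* We add a loop labeled $e$ to every state of $\mathcal B$. This does not change its language. We use tables with a hidden bit of level $n$. Their width is $m+g$, where $g$ bounds the number of gates of each circuit. The first $m$ bits of a row form its *state*.

Let $P$ be the set of tables satisfying the following conditions.

- The first row has letter $e$ and carries the initial state. The last row carries the final state.
- Consider any row other than the first, with letter $a$ and state $q'$, and let $q$ be the state of the previous row. Its remaining bits list the values of the gates of $\Gamma_a$ on $(q,q')$, and the output gate has value $1$.

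These tables describe exactly the accepting runs of $\mathcal B$, so $\pi(P)=L(\mathcal B)$.

The correctness of one gate involves at most three bits, located in two consecutive rows. Hence, $P$ is defined by polynomially many constraints. By Lemma 3.5, we have $P=P_1\cap\dots\cap P_r$, where the $P_j$ are $\Pi_{n+1}$ languages whose DFAs are computable in logarithmic space.

We claim that $L$ is $\Sigma_n$-separable from $L(\mathcal B)$ if and only if $\pi^{-1}(L)$ is $\Sigma_n$-separable from $P$. If $S$ separates the first pair, then $\pi^{-1}(S)$ separates the second.

Conversely, let $x\in L$ and $y\in L(\mathcal B)$ with $x\preceq_{n,k}y$. For $d\ge1$, define
$$\psi_d(a_1\cdots a_\ell)=e^d\,a_1e^d\cdots a_\ell e^d.$$
For $d$ large, the added loops allow us to pad an accepting run on $y$ into a table of $P$ with label $\psi_d(y)$. We write its bits with $h_0$ and $h_1$. We also take the table with label $\psi_d(x)$ in which every bit is written $h_0$; it belongs to $\pi^{-1}(L)$. Lemma 2.2(2) gives $\psi_d(x)\preceq_{n,k}\psi_d(y)$. By Lemma 3.4, the table for $x$ is below the table for $y$. This proves the claim.

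We now apply Lemma 6.1 to $\pi^{-1}(L)$ and $P_1,\dots,P_r$. This gives an equivalent instance of $\Sigma_{n+1}$-covering, whose first language $G$ does not depend on $\mathcal B$. Since $n+1\ge3$, Theorem 4.1 turns it into an equivalent instance of $\Sigma_{n+1}$-separation. Its first language $L'$ and its alphabet do not depend on $\mathcal B$ either. ∎

Let $\mathrm{Sep}_n(L)$ be the following problem: given an NFA over the alphabet of $L$, decide whether $L$ is $\Sigma_n$-separable from its language. A *polynomial-space reduction* has a write-only output tape, and its output may be exponentially long.

**Corollary 6.3.** *Let $n,L,L'$ be as in Theorem 6.2. Every problem that reduces to $\mathrm{Sep}_n(L)$ in polynomial space reduces to $\mathrm{Sep}_{n+1}(L')$ in logarithmic space.*

*Proof.* Let $z\mapsto\mathcal A_z$ be the given reduction. The states of $\mathcal A_z$ can be numbered with polynomially many bits. By rerunning the reduction, one tests in polynomial space whether a state is initial or final, and whether a triple is a transition.

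Hence, a nondeterministic polynomial-space machine with input $z$ can guess an accepting run of $\mathcal A_z$ while printing its label. We may assume that it has a unique accepting configuration.

Its configurations form the states of a succinct automaton for $L(\mathcal A_z)$, in which steps that print nothing are labeled $e$. Circuits for the one-step relation are computable from $z$ in logarithmic space. It remains to apply Theorem 6.2. ∎

## 7. The lower bounds

We are ready to prove Theorem 1.1. We begin with separation and then transfer the bound to membership.

### 7.1. Separation and covering

**Proposition 7.1.** *For every $n\ge3$, there is a regular language $L_n$ such that $\mathrm{Sep}_n(L_n)$ is $(n-3)$-EXPSPACE-hard under logarithmic-space reductions.*

*Proof.* Let $L_2=a^*$. For $n\ge2$, let $L_{n+1}$ be the language $L'$ that Theorem 6.2 associates with $n$ and $L_n$.

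Every PSPACE problem reduces to $\mathrm{Sep}_2(L_2)$ in polynomial space: solve it, and output an automaton for $\emptyset$ or for $a^*$ according to the answer. Corollary 6.3 gives the case $n=3$.

Assume the result for $n$, and let $h=n-3$. Consider a problem $Q$ decidable in space
$$\exp_{h+1}(p(s))=\exp_h\big(2^{p(s)}\big),$$
where $p$ is a polynomial. Appending $2^{p(s)}$ padding symbols to each input of length $s$ gives a problem $Q'$ in $h$-EXPSPACE. By induction, $Q'$ reduces to $\mathrm{Sep}_n(L_n)$ in logarithmic space.

Composing the padding with this reduction, without storing the padded word, reduces $Q$ to $\mathrm{Sep}_n(L_n)$ in polynomial space. By Corollary 6.3, $Q$ reduces to $\mathrm{Sep}_{n+1}(L_{n+1})$ in logarithmic space. ∎

This proves the first item of Theorem 1.1.

### 7.2. Membership and dot-depth

To handle the successor relation, we use the standard technique of inserting long neutral factors. Let $\gamma:D^*\to B^*$ be a non-erasing morphism and let $z\in B^+$. For $u=a_1\cdots a_\ell$, define
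$$u^{[N]}=z^N\gamma(a_1)z^N\cdots\gamma(a_\ell)z^N.$$

**Lemma 7.2.** *If $u\equiv_{n,k}v$ and $N$ is large enough, then $u^{[N]}$ and $v^{[N]}$ satisfy the same $\Sigma_n^+$ sentences of rank at most $k$.*

*Proof.* Let $\overrightarrow z=zzz\cdots$ and $\overleftarrow z=\cdots zzz$. For $N$ large, the word $z^N$ and the labeled linear order $\overrightarrow z\,\overleftarrow z$ satisfy the same first-order sentences of rank $k+1$. This equivalence is compatible with concatenation, and the additional predicates are definable with one quantifier. We may therefore replace each displayed factor $z^N$ by $\overrightarrow z\,\overleftarrow z$.

After regrouping, $u^{[N]}$ becomes the ordered sum
$$\overrightarrow z\ \ \big(\overleftarrow z\,\gamma(a_1)\,\overrightarrow z\big)\cdots\big(\overleftarrow z\,\gamma(a_\ell)\,\overrightarrow z\big)\ \ \overleftarrow z,$$
and similarly for $v$. No successor pair joins two different summands, and the first and last positions lie in the two outer summands.

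In the Ehrenfeucht–Fraïssé game for $\Sigma_n^+$, Duplicator copies moves made in the outer summands. For other moves, she chooses the summand by her winning strategy for $\Sigma_n$ on $u$ and $v$, and copies the position inside the summand. This preserves all predicates. ∎

*Proof of Theorem 1.1, second item.* Let $n\ge4$. By Proposition 7.1, $\Sigma_{n-1}$-separation is $(n-4)$-EXPSPACE-hard over a fixed alphabet. Given an instance, Theorem 5.1 produces a star-free language $F$.

Add a new letter $\circ$, and let $F^\circ$ be the inverse image of $F$ under the morphism that erases it. A DFA and the syntactic morphism of $F^\circ$ are obtained from those of $F$ by letting $\circ$ act as the identity.

If the instance is positive, then $F^\circ\in\Pi_n$. Otherwise, for every $k$ there are $w\in F$ and $w'\notin F$ with $w\equiv_{n,k}w'$. Lemma 7.2, with $z=\circ$ and $\gamma$ the inclusion, shows that $F^\circ\notin\mathcal B\Sigma_n^+$.

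This gives the lower bound for every class between $\Pi_n$ and $\mathcal B\Sigma_n^+$. Taking complements gives it for $\Sigma_n$ and $\Sigma_n^+$.

It remains to pass to two letters. Number the letters of $F^\circ$ from $1$ to $d$, and let $\gamma$ send the $i$-th letter to $a^ib^{d+1-i}$. This morphism is injective, and $\gamma(F^\circ)$ has a DFA of polynomial size.

The image of $\gamma$ is defined by conditions on prefixes, suffixes and factors of bounded length. On this image, the property "the code of the $i$-th letter starts at position $x$" has both an existential and a universal definition in the signature with successor. Translating a sentence for $F^\circ$ into one for $\gamma(F^\circ)$ therefore adds no alternation. Thus, $\gamma(F^\circ)$ is always star-free, and it belongs to $\mathcal B\Sigma_n^+$ for positive instances. For negative instances, Lemma 7.2 with $z=\gamma(\circ)$ shows that it does not. ∎

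*Proof of Corollary 1.2.* Suppose that some algorithm runs in time $\exp_h(p(s))$ for a polynomial $p$. Theorem 1.1 with $n=h+5$ then places every $(h+1)$-EXPSPACE problem in $h$-EXPSPACE. This contradicts the space hierarchy theorem. ∎

**Remark 7.3.** A language belongs to a class exactly when it is separable from its complement. Hence, the bound of Theorem 1.1(2) also holds for separation and covering, for all six classes.

## 8. Conclusion

We proved that the lower bounds for membership, separation and covering in the quantifier alternation and dot-depth hierarchies grow by one exponential per level. In particular, from level five onward, no test on the syntactic monoid that runs in polynomial space can characterize a level. We also proved that $\Sigma_n$-covering is equivalent to $\Sigma_{n+1}$-membership for $n\ge3$. Passing from membership to covering, as advocated in [PZ18a], thus adds no difficulty for the hierarchy of classes $\Sigma_n$ as a whole.

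We prove no upper bound, and we do not claim that the offsets $3$ and $4$ in Theorem 1.1 are optimal. It would be interesting to determine the exact complexity of each level. Two further questions are whether dot-depth can be approximated in elementary time, and whether the same lower bounds hold for other concatenation hierarchies, such as the group hierarchy.
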